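\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bR}{\mathbb R}
\newcommand{\bT}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fq}{\mathfrak q}
\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}

\title{Euler Equations for the Quantum Anharmonic Chain\\ at Zero Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
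A ring of $N$ quantum particles, coupled by anharmonic springs, is prepared in its ground state under a slowly varying load and then released. The spring potential $W$ and Planck's constant do not depend on $N$, and $W''$ is assumed to stay in a fixed small neighbourhood of a positive constant. We prove that, on space and time scales of order $N$, the densities of strain, momentum and energy converge to the solution of the Euler equations, up to the first singularity of this solution. The equation of state is the ground state energy of the interacting quantum chain. No noise is added, no ergodic hypothesis is made, and no mean field, dilute or semiclassical limit is taken. We also prove that, up to an error which vanishes in norm, the total energy of the fluctuations around the Euler flow tends to zero. The proof rests on a bound for the growth of this energy which is too weak on general states, but closes after a cutoff to states with few excitations.
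\end{abstract}

\section{Introduction and main results}\label{sec:intro}

The {\it quantum anharmonic chain} is the simplest model of a solid with interacting phonons. Its $N$ particles are labelled by $x\in\Lambda=\mathbb Z/N\mathbb Z$. After removing the centre of mass, their displacements form a vector in $Q=\{q\in\bR^\Lambda:\sum_x q_x=0\}$, and the Hamiltonian on $L^2(Q)$ is
\begin{equation}\label{eq:H}
H_N=\sum_{x\in\Lambda}\Big(\frac{p_x^2}{2}+W(Dq_x)\Big),\qquad Dq_x=q_{x+1}-q_x,\qquad p=-i\nabla .
\end{equation}
The gradient on $Q$ is regarded as a vector in $\bR^\Lambda$. The potential $W$ is smooth, with
\begin{equation}\label{eq:W}
\sup|W''-1|\le\lambda,\qquad \sup|W^{(j)}|<\infty\quad\text{for all }j\ge3 .
\end{equation}
These conditions are invariant under $W(r)\mapsto W(\ell+\sqrt\hbar\,r)/\hbar$. We lose nothing, therefore, by setting $\hbar=1$ and the mean strain $\ell=0$.

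\medskip

We look at the chain in the variables $s=t/N$ and $y=x/N\in\bT=\bR/\mathbb Z$. At zero temperature, a small piece of the chain with strain $\zeta\in\bR$ should have the internal energy
\begin{equation}\label{eq:sigma}
\sigma(\zeta)=\lim_{N\to\infty}\sigma_N(\zeta),\qquad
\sigma_N(\zeta)=\frac1N\inf\operatorname{spec}\sum_x\Big(\frac{p_x^2}{2}+W(\zeta+Dq_x)\Big)
\end{equation}
per particle. The strain $\rho$, the velocity $v$ and the energy density $e=v^2/2+\sigma(\rho)$ are then expected to solve the Euler equations in Lagrangian coordinates,
\[
\partial_s\rho=\partial_yv,\qquad \partial_sv=\partial_y\sigma'(\rho),\qquad \partial_se=\partial_y\big(v\,\sigma'(\rho)\big).
\]
For smooth solutions the third equation follows from the first two. With $\rho=\partial_yu$ and $v=\partial_su$, these become
\begin{equation}\label{eq:euler}
\partial_s^2u=\partial_y\,\sigma'(\partial_yu),\qquad \int_\bT u\,dy=0 .
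\end{equation}

\medskip

The derivation of Euler equations from a Hamiltonian dynamics with a fixed short range interaction is a long-standing problem. The relative entropy method of Olla, Varadhan and Yau \cite{OVY} needs a classification of the stationary states, which is obtained by adding noise. The classical anharmonic chain with noise is treated in \cite{BO}. For quantum systems, Nachtergaele and Yau \cite{NY} derived the Euler equations under an ergodicity hypothesis and further assumptions. Unconditional results exist for solvable systems, such as hard rods \cite{BDS}, and for classical and quantum harmonic chains with random masses \cite{BHO,Ha}, where strain and momentum obey linear equations. They also exist when the density or the interaction is scaled with $N$; see for example \cite{DHM,CSWZ}.

\medskip

Closest to our setting is the {\it classical} chain at zero temperature \cite{BLL,OT}. There the particles do not fluctuate, $\sigma=W$, and Newton's equations are a finite difference scheme for (\ref{eq:euler}). In the quantum chain every bond has fluctuations of order one, even in the ground state. This state is not Gaussian, and $\sigma$ is not explicit. The spectral gap is of order $1/N$, like the rate at which the macroscopic profile changes, so the many-body adiabatic theorem \cite{BDF} does not apply. We are not aware of an earlier unconditional derivation of (\ref{eq:euler}) for the quantum chain with fixed $\hbar$ and a fixed anharmonic potential satisfying (\ref{eq:W}).

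\medskip

To state our results, let $u$ solve (\ref{eq:euler}), and let $q^s$ be the orthogonal projection of $(Nu(s,x/N))_{x\in\Lambda}$ onto $Q$. Put $v^s=N^{-1}\partial_sq^s$ and $J^s=-N^{-2}\partial_s^2q^s$. By (\ref{eq:euler}), $J^s$ is the load which would hold the chain in the shape $u(s,\cdot)$. We define
\begin{equation}\label{eq:G}
G_s=\frac12|p-v^s|^2+\sum_xW(Dq_x)-J^s\cdot q-c_s ,
\end{equation}
where the constant $c_s$ makes the lowest eigenvalue zero. The ground state of $G_s$ is the ground state of the loaded chain, multiplied by $e^{iv^s\cdot q}$. We allow any normalized initial data with
\begin{equation}\label{eq:init}
\la\psi_N,G_0\psi_N\ra\le\kappa/N
\end{equation}
for a fixed $\kappa$, and we write $\psi_{N,s}=e^{-iNsH_N}\psi_N$.

\begin{theorem}\label{thm:euler}
There are universal constants $\lambda_0>0$ and $m\in\mathbb N$ with the following property. Assume (\ref{eq:W}) with $\lambda\le\lambda_0$. Then the limit (\ref{eq:sigma}) exists, $\sigma\in C^{2m}(\bR)$, and $1/2\le\sigma''\le2$.

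Let $u\in C^m([0,T]\times\bT)$ solve (\ref{eq:euler}), and assume (\ref{eq:init}). Then there is $C=C(W,u,T,\kappa)$ such that, for all $s\in[0,T]$ and $f\in C^1(\bT)$, each of the quantities
\begin{gather*}
\Big\|\Big(\fr1{N}\sum_xf(x/N)\,Dq_x-\int f\rho(s)\,dy\Big)\psi_{N,s}\Big\|,\qquad
\Big\|\Big(\frac1N\sum_xf(x/N)\,p_x-\int f v(s)\,dy\Big)\psi_{N,s}\Big\|,\\
\Big|\Big\la\psi_{N,s},\frac1N\sum_xf(x/N)\Big(\frac{p_x^2}{2}+W(Dq_x)\Big)\psi_{N,s}\Big\ra-\int f e(s)\,dy\Big|
\end{gather*}
is at most $C\|f\|_{C^1}N^{-1/400}$.
\end{theorem}

{\it Remarks.} The constant $\lambda_0$ does not depend on $N$, $T$ or $u$. Neither $u$ nor the higher derivatives of $W$ need to be small. Comparison with the harmonic chain shows that $\sigma-W$ is bounded, so (\ref{eq:euler}) is nonlinear whenever $W$ is not a bounded perturbation of a parabola. We do not treat positive temperature, large $\lambda$, or times after the first shock. The exponents are not optimized.

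\medskip

Theorem \ref{thm:euler} follows from a bound on the energy of the fluctuations, which should be compared with the total energy, of order $N$.

\begin{theorem}\label{thm:energy}
Under the assumptions of Theorem \ref{thm:euler}, for all $s\in[0,T]$,
\begin{align}
\big\|{\bf 1}(G_s>N^{-9/10})\,\psi_{N,s}\big\|^2&\le CN^{-1/200},\label{eq:en1}\\
N^{-1}\la\psi_{N,s},G_s\psi_{N,s}\ra&\le CN^{-1/200}.\label{eq:en2}
\end{align}
\end{theorem}

Our strategy comes from the work of Michelangeli and Schlein on collapsing boson stars \cite{MS}. Following Hepp \cite{He}, they remove the solution of the nonlinear equation by a Weyl transformation. They observe that, once states with too many excitations are cut off, the energy of the fluctuations can be propagated through the time derivative of their generator, although the full system is supercritical. Only weak polynomial bounds are needed on the other states, and the argument works up to the blowup time.

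The obstruction here is different. The time derivative of the energy contains the fluctuation of the stress, which creates phonons of all wavelengths and is not bounded by the energy. We first remove it with a many-body phase $\Theta$ whose gradient transports the exact instantaneous ground state density. Phases of this kind are known from the fast-forward method \cite{MN}. The growth rate of the energy is then the Hessian of $\Theta$. On general states we can only bound it by $N^{-1+\gamma}$ with a small $\gamma>0$, which is useless for times of order $N$. On long waves, however, the Hessian homogenizes and is of order $N^{-1}$. A cutoff at energy $N^{-99/100}$ leaves only a few long waves, and closes the estimate.

\medskip

Section \ref{sec:gs} introduces the ground state representation, and Section \ref{sec:bounds} contains the bounds on ground states of loaded chains. In Section \ref{sec:fluct} we prove both theorems, assuming Proposition \ref{prop:key} on the growth of the energy. This proposition is proved in Section \ref{sec:growth}.

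\medskip

Solutions of (\ref{eq:euler}) with smooth data persist as long as $\partial_y\rho$ and $\partial_yv$ stay bounded. Where $\sigma'''\ne0$, these derivatives typically blow up in finite time \cite{Lax}. The steepening of the profile can be observed in the quantum chain.

\begin{corollary}
Suppose that the assumptions of Theorem \ref{thm:euler} hold for every $T<T_c$, and that $\|\partial_y\rho(s)\|_\infty+\|\partial_yv(s)\|_\infty$ is unbounded as $s\to T_c^-$. Then, with expectations taken in $\psi_{N,s}$,
\[
\limsup_{s\to T_c^-}\ \liminf_{N\to\infty}\ N\max_x\big(|\la Dq_{x+1}-Dq_x\ra|+|\la p_{x+1}-p_x\ra|\big)=\infty .
\]
\end{corollary}

\begin{proof}
For $s<T_c$, the piecewise linear interpolations of $\la Dq_x\ra$ and $\la p_x\ra$ converge to $\rho(s)$ and $v(s)$ as distributions. The Lipschitz seminorm is lower semicontinuous under this convergence.
\end{proof}

\section{Ground state representation}\label{sec:gs}

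We fix
\[
\eps=1/N,\qquad \gamma=10^{-4},\qquad k=3/\gamma,\qquad m=k+3,
\]
and we always take $\lambda\le1/2$. Constants implicit in $\lesssim$ are independent of $N$, and $|\cdot|$ is the Euclidean norm. Let $\om=(D^*D)^{1/2}=(DD^*)^{1/2}$. Its eigenvalues on $Q$ are $2\sin(\pi j/N)$, $1\le j<N$. Thus, on $Q$,
\[
4\eps\le\om\le2,\qquad \operatorname{Tr}\om^{-1}\lesssim N\log N .
\]

For $\xi,\tau\in\bR^\Lambda$ we consider, on $L^2(Q)$,
\begin{equation}\label{eq:V}
\cH=-\tfrac12\Delta+V,\qquad V(z)=\sum_x\big(W(r_x)-\tau_xDz_x\big),\qquad r=\xi+Dz .
\end{equation}
This operator has the domain of the harmonic oscillator. Let $\cE$ be its lowest eigenvalue and $e^{-S}$ its normalized ground state. We write $\E$ for the expectation with respect to $\nu=e^{-2S}dz$. Multiplication by $e^{-S}$ identifies $\cH-\cE$ with the operator
\[
L=-\tfrac12\Delta+\nabla S\cdot\nabla\quad\text{on }L^2(\nu),\qquad \la g,Lg\ra=\tfrac12\|\nabla g\|^2 .
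\]
Negative powers of $L$ are applied after subtracting the mean. Differentiating the eigenvalue equation and integrating by parts, we find
\begin{equation}\label{eq:id}
Lz=\nabla S,\quad L\nabla S=\nabla V,\quad \E\nabla S=\E\nabla V=0,\quad 2\,\E[\nabla S\otimes\nabla S]=\E\nabla^2S .
\end{equation}
If $V$ depends on a parameter, perturbation theory gives
\begin{equation}\label{eq:pert}
\partial\cE=\E\,\partial V,\qquad \partial S=L^{-1}\partial V,\qquad \partial^2\cE=\E\,\partial^2V-2\la\partial V,L^{-1}\partial V\ra .
\end{equation}
The next lemma collects standard consequences of convexity.

\begin{lemma}\label{lm:gs}
\begin{itemize}
\item[i)] $\om/2\le\nabla^2S\le2\om$.
\item[ii)] $\operatorname{Var}F\le\|\om^{-1/2}\nabla F\|^2$. In particular $L\ge2\eps$ on functions of mean zero.
\item[iii)] $\|\nabla^2g\|^2+\|\om^{1/2}\nabla g\|^2\le4\|Lg\|^2$, with the Hilbert--Schmidt norm on $\nabla^2g$.
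\item[iv)] If $\|g\|=1$, there is a coupling $(z,z')$ of $|g|^2\nu$ and $\nu$ under which $|\om^{1/2}(z-z')|^2$ has mean at most $N\|\nabla g\|^2$. Consequently, if $|\Phi(z)-\Phi(z')|\le b\,|\om^{1/2}(z-z')|$, then for every $g$
\begin{equation}\label{eq:lip}
\|\Phi g\|\le\|\Phi\|\,\|g\|+b\sqrt N\,\|\nabla g\| .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
The difference $V-\frac12(1\mp\lambda)|\om z|^2$ is convex, respectively concave. By the Feynman--Kac formula and the inequality of Pr\'ekopa, respectively H\"older, the ratio of $e^{-S}$ to the corresponding Gaussian ground state is log-concave, respectively log-convex; this is the argument of Brascamp and Lieb \cite{BL}. Hence $\sqrt{1-\lambda}\,\om\le\nabla^2S\le\sqrt{1+\lambda}\,\om$. Part ii) is their inequality $\operatorname{Var}F\le\E\,\nabla F\cdot(2\nabla^2S)^{-1}\nabla F$. Part iii) follows from Bochner's identity
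\[
4\|Lg\|^2=\|\nabla^2g\|^2+2\,\E\,\nabla\bar g\cdot\nabla^2S\,\nabla g .
\]
In the variable $\om^{1/2}z$, the Hessian of $2S$ is at least one. By the Talagrand and logarithmic Sobolev inequalities \cite{OV}, the optimal coupling has cost at most $2\,\E|g|^2\log|g|^2\le4\|\om^{-1/2}\nabla g\|^2$. This gives iv).
\end{proof}

\section{Bounds on ground states of loaded chains}\label{sec:bounds}

We study $L$ through the diffusion generated by $-L$,
\begin{equation}\label{eq:sde}
dX_t=-\nabla S(X_t)\,dt+dB_t,\qquad X_0=z,
\end{equation}
where $B$ is a Brownian motion in $Q$. In this section $t$ is the time of this diffusion, and $\E_t$ is the conditional expectation given the noise up to time $t$. By Lemma \ref{lm:gs} i), two solutions with the same noise approach each other at least as fast as $e^{-2\eps t}$. There is therefore a unique stationary solution driven by a two-sided $B$. It is a continuous time version of the $\nabla\phi$ model \cite{FS}. For that model, $L^p$ estimates at small ellipticity contrast were used in \cite{CS}, the regularity of the surface tension was studied in \cite{AW}, and a two-scale expansion with common noise appears in \cite{AD}. Our arguments are related to these works, and to the forward-backward equations of \cite{GM}.

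\medskip

Write $W(r)=r^2/2+U(r)$, so that $|U''|\le\lambda$, and put $n=\xi-\tau+U'(r)$. By (\ref{eq:id}), $(L+\om)(\nabla S-\om z)=D^*n$. It\^o's formula then gives
\[
\nabla S(X_t)=\om X_t+\E_t\int_t^\infty e^{-\om(t'-t)}D^*n_{t'}\,dt' .
\]
Inserting this in (\ref{eq:sde}), we obtain a closed equation for $r_t=\xi+DX_t$:
\begin{equation}\label{eq:fix}
r_t=\xi+De^{-\om t}z+D\int_0^te^{-\om(t-t')}dB_{t'}-\big(\mathcal T(\xi-\tau+U'(r))\big)_t ,
\end{equation}
where
\[
(\mathcal Tn)_t=\int_0^t dt''\,\om e^{-\om(t-t'')}\,\E_{t''}\int_{t''}^\infty dt'\,\om e^{-\om(t'-t'')}n_{t'} .
\]
For the stationary solution, the term with $z$ is absent and $\int_0^t$ becomes $\int_{-\infty}^t$. Let $\cB(p,\beta,\delta)$ be the space of processes with norm
\[
\Big(\E\int_0^\infty\sum_x\big|(1+t)^\beta e^{\delta\eps t}n_t(x)\big|^p\,dt\Big)^{1/p}.
\]
Lemma \ref{lm:T}, at the end of this section, bounds $\mathcal T$ on these spaces. We also use the Landau--Kolmogorov inequality for a function $w$ on a fixed interval with values in a Banach space:
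\begin{equation}\label{eq:LK}
\|w\|\le A,\quad\|w^{(n)}\|\le A'\qquad\Longrightarrow\qquad\|w^{(j)}\|\lesssim A^{1-j/n}(A+A')^{j/n}\quad(j\le n).
\end{equation}

\begin{proposition}[Regularity]\label{prop:reg}
Let $\lambda\le\lambda_0$. Suppose that $\xi,\tau$ depend on a parameter $s$, with derivatives of orders $1,\dots,k$ bounded in $\ell^\infty$. Let $A(z)=\sum_xa_x(s,r_x)$, where $\partial_s^j\partial_r^la_x$ is bounded for $j\le k$ and $l\ge1$. Then $F=L^{-2}A$ satisfies, for all $j\le k$ and $z,h\in Q$,
\[
|\partial_s^j\nabla F(z)|\lesssim N^2,\qquad \|\partial_s^j\nabla^2F(z)\|\lesssim N^\gamma,\qquad
\big|\partial_s^j\big(\nabla^2F(z)-\nabla^2F(0)\big)h\big|\lesssim N^\gamma|z|\,|\om h| .
\]
\end{proposition}

\begin{proof}
We differentiate (\ref{eq:fix}) in a set $I$ of directions. A {\it rough} direction is $h\cdot\nabla_z$ with $|h|\le1$. A {\it mild} direction is either $\partial_s$, or $h\cdot\nabla_z$ with $|\om h|\le1$. Suppose that $I$ consists of $i\le2$ rough and $j\le k+1$ mild directions. With $\eta=\gamma/6$ and $\theta=\eta/(k+1)$, let $\cB_I=\cB(p,\beta,\delta)$, where
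\[
1/p=i(1/2-\eta)+j\theta,\qquad \beta=i/2,\qquad \delta=i/2-j\theta .
\]
Lemma \ref{lm:T} applies to these finitely many spaces, and we choose $\lambda_0$ so that $\lambda_0\|\mathcal T\|\le1/2$ on each of them. By H\"older's inequality, $\cB_I\cdot\cB_{I'}\subset\cB_{I\sqcup I'}$.

The derivative $r^I$ solves
\begin{equation}\label{eq:der}
r^I+\mathcal T\big(U''(r)r^I\big)=b^I-\sum\mathcal T\big(U^{(l+1)}(r)\,r^{I_1}\cdots r^{I_l}\big),
\end{equation}
where the sum runs over the partitions of $I$ into $l\ge2$ sets, and $b^I$ is the derivative of $\xi+De^{-\om t}z-\mathcal T(\xi-\tau)$. For a single rough direction,
\[
|De^{-\om t}h|\lesssim(1+t)^{-1}e^{-2\eps t},
\]
and so $\|b^I\|_{\cB_I}\lesssim1$, because $p>2$. If $I$ contains only mild directions, $b^I$ is the sum of a bounded function and $\mathcal T$ applied to a bounded function. Its norm is then $\lesssim N^{2/p}=N^{2j\theta}$. In all other cases $b^I=0$. By induction,
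\begin{equation}\label{eq:rI}
\|r^I\|_{\cB_I}\lesssim N^{2j\theta}.
\end{equation}

The same induction shows that these derivatives exist and are continuous in $\cB_I$. Indeed, a difference quotient satisfies the analogue of (\ref{eq:der}), with bounded coefficients that converge locally in measure. It lies a priori in the space of the previous step, or in $\cB(2,0,-1)$ at the first step. Since $\lambda\|\mathcal T\|\le1/2$ also on the sum of the two spaces, it equals the Neumann series solution in $\cB_I$. It converges there by dominated convergence.

Finally,
\[
F(z)-F(z')=\int_0^\infty t\,\E\big[A(X_t^z)-A(X_t^{z'})\big]dt .
\]
If $i\ge1$, the derivative of $a_x(s,r_t(x))$ in the directions $I$ is a finite sum of processes $n$, each of norm $\lesssim N^{2\eta}$ in one of our spaces with $i$ rough directions. By H\"older's inequality, $\E\int t\sum_x|n_t(x)|\,dt$ is bounded by this norm times $CN^{4\eta}$ if $i=2$, and times $CN^{3/2+2\eta}$ if $i=1$. This proves the first two bounds. The third follows by adding $h$ as a mild direction and integrating along the segment from $0$ to $z$.
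\end{proof}

The same argument applies to the stationary solution, in the norms $(\eps\,\E\sum_x|n_0(x)|^p)^{1/p}$, with $p=4m/j$ for the $j$-th derivative. After decreasing $\lambda_0$, it gives
\begin{equation}\label{eq:stat}
\E|\partial_s^jr_t|^2+\E|\partial_s^jW'(r_t)|^2\lesssim N\qquad(1\le j\le2m),
\end{equation}
whenever the derivatives of $\xi,\tau$ of orders $1,\dots,j$ are bounded in $\ell^\infty$.

\medskip

Objects that belong to the homogeneous chain $\xi\equiv\zeta$, $\tau=0$ will carry a superscript $\zeta$. The stationary processes $X^\zeta$ are all driven by the same noise. By translation invariance and Lemma \ref{lm:gs} ii),
\begin{equation}\label{eq:log}
\E X^\zeta(x)=0,\qquad \E X^\zeta(x)^2\lesssim\log N,\qquad \operatorname{Var}W'(r^\zeta(x))\lesssim1 .
\end{equation}

\begin{proposition}[Equation of state]\label{prop:eos}
Let $\lambda\le\lambda_0$. The limit (\ref{eq:sigma}) exists, $\sigma\in C^{2m}$, and $1/2\le\sigma_N'',\sigma''\le2$. Uniformly on $\bR$, we have $|\sigma_N-\sigma|+|\sigma_N'-\sigma'|\lesssim\eps^{1-\gamma}$.
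\end{proposition}

\begin{proof}
By (\ref{eq:pert}), $\sigma_N'(\zeta)=\E W'(r^\zeta(x))$. Hence (\ref{eq:stat}) bounds $\sigma_N^{(j)}$ for $2\le j\le2m+1$. The equation $\partial_\zeta r=1-\mathcal T(U''\partial_\zeta r)$ gives $\sigma_N''=\E[W''\partial_\zeta r]=1+O(\lambda)$, with a universal constant.

Next we claim that
\[
\big|(N+N')\sigma_{N+N'}-N\sigma_N-N'\sigma_{N'}\big|\lesssim\log(N+N') .
\]
To see this, replace $W(\zeta+r)$ by $W(\zeta+r)-W(\zeta)-W'(\zeta)r\in[0,r^2]$, which leaves the left side unchanged. Restoring the free centres of mass does not change the bottom of the spectra. One ring of length $N+N'$ differs from two rings of lengths $N$ and $N'$ by reconnecting two bonds. As a trial state for either system, take the ground state of the other, times a fixed Gaussian in each normalized centre of mass coordinate. By (\ref{eq:log}), the new bonds cost $O(\log(N+N'))$. This proves the claim.

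Subadditivity up to a logarithmic error implies that $\sigma_N$ converges \cite{dBE}. Repeated doubling gives $|\sigma_N-\sigma|\lesssim N^{-1}\log N$. The remaining statements follow from (\ref{eq:LK}).
\end{proof}

We now show that a chain with $\tau\simeq\sigma'(\xi)$ has local strain close to $\xi$.

\begin{proposition}[Local equilibrium]\label{prop:le}
Let $\lambda\le\lambda_0$, and put
\[
d=N^\gamma\big(|D\xi|+\eps^{1/2}\big)+\min_{c\in\bR}|\tau-\sigma'(\xi)-c| .
\]
Then $|D\,\E z|\lesssim d$. If $d+\|\xi\|_\infty\lesssim1$, then also
\begin{equation}\label{eq:le-en}
\sum_x\Big|\E\big[\tfrac12(\nabla S)_x^2+W(r_x)\big]-\sigma(\xi_x)\Big|\lesssim\sqrt N .
\end{equation}
\end{proposition}

\begin{proof}
Let $X$ be the stationary diffusion, and define the $\bR^\Lambda$-valued process
\[
Z_t=\big(L^{-1}W'(r)\big)(X_t)=\int_t^\infty\E_t\big[W'(r_{t'})-\E W'(r)\big]dt' .
\]
By (\ref{eq:id}), $\E W'(r)-\tau$ is a constant vector, and $\nabla S(X_t)=D^*Z_t$. Thus
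\begin{equation}\label{eq:fb}
dX=-D^*Z\,dt+dB,\qquad dZ=-\big(W'(r)-\E W'(r)\big)dt+d(\text{martingale}).
\end{equation}

We first show that, in $L^2$ and uniformly in $\zeta$,
\begin{equation}\label{eq:corr}
\|\partial_\zeta X^\zeta(x)\|+\|\partial_\zeta Z^\zeta(x)\|\lesssim N^\gamma .
\end{equation}
By (\ref{eq:stat}), $\|\partial_\zeta^kX^\zeta(x)\|\lesssim N$. The first bound follows from (\ref{eq:log}) and (\ref{eq:LK}). The projection of $Z^\zeta$ onto $Q$ has mean square
\[
\E|\om^{-1}\nabla S^\zeta|^2=\tfrac12\operatorname{Tr}(\om^{-2}\E\nabla^2S^\zeta)\lesssim N\log N .
\]
The spatial average of $Z^\zeta$ is $L^{-1}w$, with $w=\eps\,\partial_\zeta V$. Since $\sigma_N''\ge0$, (\ref{eq:pert}) gives $\la w,L^{-1}w\ra\lesssim\eps$, and the spectral gap gives $\|L^{-1}w\|\lesssim1$. Hence $\|Z^\zeta(x)\|\lesssim\sqrt{\log N}$. In the integral defining $Z_0^\zeta(x)$, the integrand is $O(e^{-2\eps t'})$, and its $\zeta$-derivatives are $O(1)$ by (\ref{eq:stat}). By (\ref{eq:LK}), its first derivative is $O(e^{-\eps t'})$, so the times $t'>N^2$ contribute $O(1)$ to $Z_0^\zeta(x)$ and to its derivative. The remaining integral is $O(\sqrt{\log N})$ and has $k$-th derivative $O(N^2)$. Another use of (\ref{eq:LK}) proves (\ref{eq:corr}).

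Now put $\tilde X(x)=X^{\xi_x}(x)$, $\tilde Z(x)=Z^{\xi_x}(x)$ and $\tilde r(x)=r^{\xi_x}(x)$. From (\ref{eq:fb}),
\begin{gather*}
d\tilde X=(-D^*\tilde Z+e_1)\,dt+dB,\qquad \tilde r=\xi+D\tilde X-e_2,\\
d\tilde Z=-\big(W'(\tilde r)-\sigma_N'(\xi)\big)dt+d(\text{martingale}),
\end{gather*}
where
\[
e_1(x)=(Z^{\xi_{x-1}}-Z^{\xi_x})(x-1),\qquad e_2(x)=(X^{\xi_{x+1}}-X^{\xi_x})(x+1).
\]
By (\ref{eq:corr}), $\|e_1\|+\|e_2\|\lesssim N^\gamma|D\xi|$. The differences $X'=X-\tilde X$ and $Z'=Z-\tilde Z$ are jointly stationary, and $X'$ has finite variation. The identity $\frac d{dt}\E[DX'\cdot Z']=0$ reads
\[
\|D^*Z'\|^2+\E\big[DX'\cdot(W'(r)-W'(\tilde r))\big]=-\E[e_1\cdot D^*Z']+\E[DX']\cdot(\tau-\sigma_N'(\xi)-c),
\]
for any constant $c$. Here $DX'=r-\tilde r-e_2$, and $1/2\le W''\le2$. The Cauchy--Schwarz inequality and Proposition \ref{prop:eos} give
\[
\|D^*Z'\|+\|r-\tilde r\|\lesssim d .
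\]
Since $\E\tilde r=\xi$, the first claim follows. The vector with components $(\nabla S)_x(X)-(\nabla S^{\xi_x})_x(X^{\xi_x})$ equals $D^*Z'+e_1$, so its norm is also $\lesssim d$. Because $\E[\frac12(\nabla S^\zeta)_x^2+W(r^\zeta_x)]=\sigma_N(\zeta)$, we obtain (\ref{eq:le-en}) from the Cauchy--Schwarz inequality.
\end{proof}

It remains to bound the operator $\mathcal T$.

\begin{lemma}\label{lm:T}
Let $1<p<\infty$, $0\le\beta<2-1/p$ and $|\delta|\le1$. Then $\mathcal T$ is bounded on $\cB(p,\beta,\delta)$, with a norm bounded in terms of $p$ and $\beta$ only. Its stationary version is bounded, uniformly in $N$, in the norm $(\E\sum_x|n_0(x)|^p)^{1/p}$.
\end{lemma}

\begin{proof}
We use Lamberton's theorem \cite{La}: if $e^{-tA}$ is a symmetric Markov semigroup, then $n\mapsto\int_0^tAe^{-(t-t')A}n_{t'}dt'$ is bounded on space-time $L^p$, for $1<p<\infty$. By subordination, $e^{-\om t}$ is such a semigroup. Taking the direct sum over $N$, we get a bound independent of $N$. Now $\mathcal T$ is the composition of this map, a conditional expectation, and the adjoint map. This settles the case $\beta=\delta=0$. The stationary bound follows by applying it to ${\bf 1}_{[0,R]}n$ and letting $R\to\infty$.

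On $\ell^p$ we have $\|\om^2e^{-\om t}\|\lesssim t^{-2}e^{-2\eps t}$. For $t\le N$ this is the analyticity of the semigroup. For $t\ge N$ it follows by bounding the $\ell^1$ norm of the convolution kernel by the Hilbert--Schmidt norm of the operator. Integrating over $t''\le\min(t,t')$, we see that the operator valued kernel of $\mathcal T$ satisfies
\[
\|\mathcal T(t,t')\|\lesssim e^{-2\eps|t-t'|}\frac{\min(a,a')}{|a-a'|(a+a')},\qquad a=1+t,\quad a'=1+t' .
\]
If $w$ is the weight, the kernel of $w\mathcal Tw^{-1}-\mathcal T$ is therefore bounded by a constant times
\[
\frac{\min(a,a')\,|(a/a')^\beta-1|}{|a-a'|(a+a')}+\eps e^{-\eps|t-t'|}.
\]
The second term is an integrable convolution kernel. The first is homogeneous of degree $-1$, and at $a=1$ it is integrable over $(0,\infty)$ against $(a')^{-1/p}$, since $\beta+1/p<2$. Schur's test concludes the proof.
\end{proof}

\section{Fluctuation dynamics and proof of Theorems \ref{thm:euler} and \ref{thm:energy}}\label{sec:fluct}

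From now on $t=Ns$ is the physical time, and $v=v^s$, $J=J^s$. We remove the macroscopic motion by setting
\[
\phi_t(z)=\exp\Big(-iv\cdot z-\frac i2\int_0^t|v|^2dt'\Big)\,\psi_{N,s}(q^s+z).
\]
Then $i\partial_t\phi_t=\cH_t\phi_t$, where $\cH_t$ is the operator (\ref{eq:V}) with
\[
\xi=Dq^s,\qquad D^*\tau=J,\qquad \tau\in Q .
\]
The same transformation takes $G_s$ to $\cG_t=\cH_t-\cE_t$. The $s$-derivatives of $\xi,\tau$ of orders $0,\dots,k+1$ are bounded in $\ell^\infty$. Moreover $\|D\xi\|_\infty\lesssim\eps$, and (\ref{eq:euler}) gives $\tau_x=\sigma'(\xi_x)+c+O(\eps)$. Proposition \ref{prop:le} thus applies with $d\lesssim\eps^{1/2-\gamma}$. Together with Lemma \ref{lm:gs}, it yields
\begin{equation}\label{eq:z}
\E|z|^2\lesssim N^{1+2\gamma},\qquad \||z|g\|^2\lesssim N^{1+2\gamma}\|g\|^2+N^2\|\nabla g\|^2 .
\end{equation}

The main step in the proof of both theorems is the following bound.

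\begin{proposition}\label{prop:key}
Under the assumptions of Theorem \ref{thm:euler}, let $\phi'={\bf 1}(\cG_t\le N^{-9/10})\phi_t$ and $\phi''=\phi_t-\phi'$. Then $\|\phi''\|^2\lesssim N^{-1/200}$ for $0\le t\le NT$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:energy}]
Proposition \ref{prop:key} is (\ref{eq:en1}). To prove (\ref{eq:en2}), note that
\begin{equation}\label{eq:pg}
p(e^{-S}g)=ie^{-S}(g\nabla S-\nabla g).
\end{equation}
Applying (\ref{eq:lip}) to $\Phi=h\cdot\nabla S$, we find, for all $h\in Q$ and all $\phi$,
\begin{equation}\label{eq:p}
\|h\cdot p\,\phi\|^2\lesssim|\om^{1/2}h|^2\,\la\phi,(1+N\cG_t)\phi\ra .
\end{equation}
We have $|\om^{1/2}v|^2\le|v||Dv|\lesssim1$ and $|J|^2\lesssim\eps$. By (\ref{eq:z}) and (\ref{eq:p}), the operator $P=v\cdot p+J\cdot z$ satisfies $\|P\phi\|^2\lesssim N\la\phi,(1+\cG_t)\phi\ra$. Therefore
\begin{equation}\label{eq:P}
|\la\phi_t,P\phi_t\ra|\le\|P\phi'\|+\|\phi''\|\,\|P\phi_t\|\le\tfrac12\la\phi_t,\cG_t\phi_t\ra+CN^{1-1/200}.
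\end{equation}
In the new frame, the conserved operator $H_N$ is $\cG_t+P+\cE_t+|v|^2/2$. By (\ref{eq:pert}), and since $D^*\E W'(r)=J=-\partial_tv$,
\[
\partial_t\big(\cE_t+|v|^2/2\big)=-\partial_tJ\cdot\E z=O(\eps^{1-\gamma}).
\]
Conservation of energy, (\ref{eq:init}) and (\ref{eq:P}) now imply (\ref{eq:en2}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:euler}]
The properties of $\sigma$ were shown in Proposition \ref{prop:eos}. Let $\|f\|_{C^1}\le1$, and let $h$ be the projection of $(\eps f(\eps x))_x$ onto $Q$. Then $|h|\lesssim\eps^{1/2}$ and $|Dh|\lesssim\eps^{3/2}$. Up to errors $O(\eps)$, the first two quantities in the theorem are $\|h\cdot Dz\,\phi_t\|$ and $\|h\cdot p\,\phi_t\|$. By (\ref{eq:z}) and (\ref{eq:p}), their squares are $\lesssim\eps\la\phi_t,(1+\cG_t)\phi_t\ra\lesssim N^{-1/200}$.

For the third quantity, consider
\[
H_f=\sum_xf(\eps x)\big(\tfrac12(p_x+v_x)^2+W(r_x)\big).
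\]
Since $\pm H_f\lesssim\cG_t+N$, Theorem \ref{thm:energy} allows us to replace $\phi_t$ by $\phi'/\|\phi'\|=e^{-S}g$ in the expectation of $H_f$, with an error $O(N^{1-1/400})$. We have $\|\nabla g\|^2\lesssim N^{-9/10}$. In the coupling of Lemma \ref{lm:gs} iv), the vectors $D(z-z')$ and $\nabla S(z)-\nabla S(z')$ thus have mean square $\lesssim N^{1/10}$, while $Dz'$ and $\nabla S(z')$ have mean square $\lesssim N$. Using (\ref{eq:pg}), we obtain
\[
\la e^{-S}g,H_fe^{-S}g\ra=\sum_xf(\eps x)\,\E\big[\tfrac12v_x^2+\tfrac12(\nabla S)_x^2+W(r_x)\big]+O(N^{11/20}).
\]
The claim follows from (\ref{eq:le-en}).
\end{proof}

\section{Control of the growth of the fluctuation energy}\label{sec:growth}

In this section we prove Proposition \ref{prop:key}. We define the phase
\[
\Theta=-L^{-2}\partial_tV=-\eps L^{-2}\partial_sV .
\]
By (\ref{eq:pert}), $L\Theta=-\partial_tS$. This is the continuity equation for $\nu$ with velocity $\nabla\Theta$, that is,
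\begin{equation}\label{eq:cont}
\partial_t\,\E\Phi=\E\big[(\partial_t+\nabla\Theta\cdot\nabla)\Phi\big].
\end{equation}
Proposition \ref{prop:reg} applies with $a_x=(\partial_s\xi_x)W'(r)-(\partial_s\tau_x)r$. For $j\le k$ it gives $|\partial_s^j\nabla\Theta|\lesssim N$ and
\begin{equation}\label{eq:weak}
\|\partial_t^j\nabla^2\Theta(z)\|\lesssim\eps^{1+j-\gamma},\qquad
\big|\partial_t^j\big(\nabla^2\Theta(z)-\nabla^2\Theta(0)\big)h\big|\lesssim\eps^{1+j-\gamma}|z|\,|\om h| .
\end{equation}
The first ingredient of the proof, shown in Section \ref{sec:long}, removes the loss $\eps^{-\gamma}$ on long waves.

\begin{proposition}\label{prop:long}
For $j=0,1$ and all $h\in Q$,
\[
|\partial_t^j\nabla\Theta(0)|\lesssim\eps^{j+1/2-3\gamma},\qquad
|\partial_t^j\nabla^2\Theta(0)h|\lesssim\eps^j\big(\eps|h|+\eps^{1/40}|\om h|\big).
\]
\end{proposition}

The second ingredient, deduced from the first in Section \ref{sec:form}, concerns the form
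\[
\fq(g)=-\E\big[\nabla\bar g\cdot\nabla^2\Theta\,\nabla g\big]+\operatorname{Im}\E\big[g\,\nabla R\cdot\nabla\bar g\big],\qquad R=\partial_t\Theta+\tfrac12|\nabla\Theta|^2+\cE_t .
\]

\begin{proposition}\label{prop:form}
Let $\mu=\eps^{99/100}$ and $\fe(g)=\|\nabla g\|^2+\mu^{-1}\|Lg\|^2$. For all $g$ in the domain of $L$,
\[
|\fq(g)|\lesssim\eps\,\fe(g)+\eps^{2-6\gamma}\|g\|^2 .
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Write $\phi_t=e^{i\Theta-S}\chi_t$. Since $L\Theta=-\partial_tS$, the Schr\"odinger equation becomes
\[
(\partial_t+\nabla\Theta\cdot\nabla)\chi=-i(L+R)\chi .
\]
Taking the gradient and using (\ref{eq:cont}), we find $\partial_t\la\chi,L\chi\ra=\fq(\chi)$. More precisely, this computation shows that $\tilde\cG=e^{i\Theta}\cG_te^{-i\Theta}$ satisfies
\begin{equation}\label{eq:comm}
\la w,(\partial_t\tilde\cG)w\ra+2\operatorname{Im}\la\tilde\cG w,\cH_tw\ra=\fq(g),\qquad w=e^{i\Theta-S}g,
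\end{equation}
for $w\in C_c^\infty$. By (\ref{eq:weak}), $\tilde\cG$ has the same domain as $\cH_t$, and (\ref{eq:comm}) extends to this domain by continuity.

We cut off the energy at $\mu$ by setting
\[
\alpha(t)=\Big\la\chi_t,\frac L{L+\mu}\chi_t\Big\ra=1-\mu\la\phi_t,(\tilde\cG+\mu)^{-1}\phi_t\ra .
\]
With $g=(L+\mu)^{-1}\chi_t$, (\ref{eq:comm}) gives $\alpha'=\mu\,\fq(g)$. Moreover $\mu\,\fe(g)\le2\alpha$ and $\|g\|\le1/\mu$. By Proposition \ref{prop:form},
\[
|\alpha'|\lesssim\eps\,\alpha+\eps^{2-6\gamma}/\mu .
\]
Gronwall's lemma gives $\alpha(t)\lesssim\alpha(0)+\eps^{1-6\gamma}/\mu$ for $t\le NT$. We obtain this first for data in the operator domain, and then for all data by density.

By Proposition \ref{prop:long} and (\ref{eq:weak}), $|\nabla\Theta(z)|\lesssim\eps^{1/2-3\gamma}+\eps^{1-\gamma}|z|$. Hence, by (\ref{eq:z}),
\begin{equation}\label{eq:phase}
\|\nabla(e^{\pm i\Theta}g)\|^2\lesssim\eps^{1-6\gamma}\|g\|^2+N^{2\gamma}\|\nabla g\|^2
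\end{equation}
for every $g$. With (\ref{eq:init}), this shows that $\alpha(0)\lesssim\eps^{1-6\gamma}/\mu$. Therefore
\[
\|{\bf 1}(L>\mu)\chi_t\|^2\le2\alpha(t)\lesssim\eps^{1/100-6\gamma}\le\eps^{1/200}.
\]
By (\ref{eq:phase}), the expectation of $\cG_t$ in the remaining vector $e^{i\Theta-S}{\bf 1}(L\le\mu)\chi_t$ is $\lesssim N^{2\gamma}\mu$. Since $N^{9/10+2\gamma}\mu\le\eps^{1/200}$, Markov's inequality concludes the proof.
\end{proof}

\subsection{The phase on long waves}\label{sec:long}

We compare $L$ with the harmonic chain whose spring constants are $\sigma''(\xi_x)$. On $Q$, let
\[
\cA=D^*\sigma''(\xi)D,\qquad \Omega=\cA^{1/2},\qquad \Gamma=\Omega^{-1}.
\]
Note that $|\Omega h|$ and $|\om h|$ are comparable.

\begin{lemma}\label{lm:lin}
For all $f\in Q$, we have $\|\nabla L^{-1}(f\cdot z)-\Gamma f\|\lesssim N^{3/4+\gamma}|f|$.
\end{lemma}

\begin{proof}
Put $F=L^{-2}(f\cdot z)$ and $\Sigma f=\E\nabla F=2\Cov(z,L^{-1}(f\cdot z))$. By (\ref{eq:pert}), $\Sigma f$ is the derivative of $\E z$ at $\eta=0$ when $V$ is replaced by $V-\eta f\cdot z$.

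Normalize $|f|=\eps^{1/2}$, and let $h=\cA^{-1}f$ and $w=\sigma''(\xi)Dh$. Then $|Dw|=\eps^{1/2}$ and $|w|\lesssim N^{1/2}$. It follows that $\|w\|_\infty+\|Dh\|_\infty\lesssim1$ and $|D^2h|\lesssim\eps^{1/2}$. Up to a constant, the potential with parameters $(\xi+\eta Dh,\tau+\eta w)$ is $V(z+\eta h)-\eta f\cdot z$. Its mean position $\bar z(\eta)$ therefore satisfies $\bar z'(0)=\Sigma f-h$. Proposition \ref{prop:le} and (\ref{eq:stat}) give
\[
|D\bar z(\eta)|\lesssim\eps^{1/2-\gamma}+\sqrt N\,\eta^2,\qquad |D\bar z''(\eta)|\lesssim\sqrt N .
\]
Taylor's formula at $\eta=\eps^{1/2}$ yields $|D\bar z'(0)|\lesssim N^\gamma$. Hence $\|\Sigma-\cA^{-1}\|\lesssim N^{3/2+\gamma}$.

Since $f\cdot z=w\cdot Dz$, Proposition \ref{prop:reg} gives $\|\nabla^2F(z)\|\lesssim N^{1/2+\gamma}|f|$. By Lemma \ref{lm:gs} ii),
\[
\|\nabla F-\Sigma f\|^2\le\sup_z\|\nabla^2F(z)\|^2\operatorname{Tr}\om^{-1}\lesssim N^{2+3\gamma}|f|^2 .
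\]

Consider the Hilbert space of functions $g$ of mean zero, with norm $\|\nabla g\|$. On this space $A=L^{-2}$ is bounded and positive, and $\iota f=f\cdot(z-\E z)$ embeds $Q$ isometrically. We have shown that $\delta=\|A\iota-\iota\Gamma^2\|\lesssim N^{3/2+\gamma}$. By the resolvent identity,
\[
\big\|A(A+b)^{-1}\iota-\iota\,\Gamma^2(\Gamma^2+b)^{-1}\big\|\le\min(2,\delta/b)\qquad(b>0).
\]
Integrating against $\pi^{-1}b^{-1/2}db$, we obtain $\|L^{-1}\iota-\iota\Gamma\|\lesssim\delta^{1/2}$.
\end{proof}

\begin{lemma}\label{lm:M0}
The symmetric solution of $M_0\Gamma+\Gamma M_0=\partial_t\Gamma$ satisfies $\|\partial_s^jM_0\|\lesssim\eps$ for $j\le2$.
\end{lemma}

\begin{proof}
The solution of $\Omega Z+Z\Omega=Y$ is $\cS Y=\int_0^\infty e^{-b\Omega}Ye^{-b\Omega}db$. We have $\partial_s\Omega=\cS\partial_s\cA$ and $M_0=-\eps\,\cS\partial_s\Omega$. Say that $Y$ has order $n\in\{0,1,2\}$ if $\|\Omega^{a-n}Y\Omega^{-a}\|\lesssim1$ for every $a\in(n-2,2)$. Orders add under multiplication, as long as the sum is at most two. For $0<\theta<1$, the Cauchy--Schwarz inequality with the weights $b^{\pm(2\theta-1)}$ and the spectral theorem give
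\[
\|\Omega^\theta(\cS Y)\Omega^{1-\theta}\|\le C_\theta\|Y\| .
\]
Since $\cS$ commutes with multiplication by powers of $\Omega$, it lowers the order by one.

For $j\le3$, write $\partial_s^j\sigma''(\xi)=c\,\sigma''(\xi)$, where $\|c\|_\infty\lesssim1$ and $\|Dc\|_\infty\lesssim\eps$. Then
\[
|(\partial_s^j\cA)h|\lesssim|\cA h|+\eps|Dh|\lesssim|\cA h| .
\]
By duality and interpolation, $\partial_s^j\cA$ has order two. Differentiating $\Omega^2=\cA$, we find inductively that $\partial_s^j\Omega$ has order one for $j\le3$. Differentiating $\Omega M_0+M_0\Omega=-\eps\,\partial_s\Omega$, we then find that $\eps^{-1}\partial_s^jM_0$ has order zero for $j\le2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:long}]
By (\ref{eq:cont}), (\ref{eq:weak}) and (\ref{eq:z}),
\[
\partial_t\E z=\E\nabla\Theta=\nabla\Theta(0)+O(\eps^{1/2-2\gamma}).
\]
Using (\ref{eq:z}) again, we see that $\int_0^s\nabla\Theta(0)\,ds'=O(\eps^{1/2-2\gamma})$. The $k$-th derivative of this integral is $O(N)$. The first claim follows from (\ref{eq:LK}), because $3/k=\gamma$.

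Let $M=\nabla^2\Theta(0)$ and $\Xi=2\Cov(z,z)$. For every $\Phi$,
\[
2\Cov(\Phi,f\cdot z)=\E\big[\nabla\Phi\cdot\nabla L^{-1}(f\cdot z)\big].
\]
We apply this to the components of $z$ and of $\nabla\Theta$. Lemma \ref{lm:lin}, (\ref{eq:weak}) and (\ref{eq:z}) give, in operator norm,
\[
\Xi=\Gamma+O(N^{3/4+\gamma}),\qquad 2\Cov(\nabla\Theta,z)=M\Gamma+O(\eps^{1/4-2\gamma}).
\]
By (\ref{eq:cont}), it follows that $\partial_t\Xi=M\Gamma+\Gamma M+O(\eps^{1/4-2\gamma})$. Put $M_1=M-M_0$ and $Y=M_1\Gamma+\Gamma M_1$. Integrating $\partial_t(\Xi-\Gamma)$, we obtain
\[
\int_0^sY\,ds'=O(\eps^{1/4-2\gamma}).
\]
By (\ref{eq:weak}) and Lemma \ref{lm:M0}, $\|\partial_sY\|\lesssim N^\gamma$. Hence (\ref{eq:LK}) gives $\|Y\|\lesssim\eps^{1/8-2\gamma}$.

The formula $M_1=\int_0^\infty e^{-a\Gamma}Ye^{-a\Gamma}da$ shows that $\|M_1{\bf 1}(\Gamma\ge b)\|\le\|Y\|/b$ for all $b>0$. Therefore
\[
\|M_1\om^{-1}\|\lesssim\|M_1\Gamma\|\le\inf_{b>0}\big(\|\Gamma\|\|Y\|/b+b\|M_1\|\big)\lesssim\eps^{1/16-2\gamma}.
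\]
Since $\|\partial_s^2M_1\om^{-1}\|\lesssim N^\gamma$, (\ref{eq:LK}) also gives $\|\partial_sM_1\om^{-1}\|\lesssim\eps^{1/32-2\gamma}\le\eps^{1/40}$. Together with Lemma \ref{lm:M0}, this proves the second claim.
\end{proof}

\subsection{The growth rate on states with few excitations}\label{sec:form}

We now prove Proposition \ref{prop:form}. Let $K=\eps^{-1/50}$, and let $\Pi={\bf 1}(\om>K\eps)$ be the projection onto short waves. We use the first bound of (\ref{eq:weak}) on $\Pi h$. On $(1-\Pi)h$ we use the second bound of (\ref{eq:weak}) and Proposition \ref{prop:long}. Since $K\eps^{1/40}\le1$, we obtain
\begin{equation}\label{eq:split}
|\partial_t^j\nabla^2\Theta(z)h|\lesssim\eps^j\big(\eps|h|+\eps^{2-\gamma}K|z|\,|h|+\eps^{1-\gamma}|\Pi h|\big),\qquad j=0,1 .
\end{equation}

Write $\fe=\fe(g)$. Lemma \ref{lm:gs} iii), and (\ref{eq:z}) applied to $|\nabla g|$, give
\begin{equation}\label{eq:few}
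\|\Pi\nabla g\|^2\lesssim\frac\mu{K\eps}\,\fe=\eps^{1/100}\fe,\qquad
\||z|\nabla g\|^2\lesssim(N^{1+2\gamma}+N^2\mu)\,\fe\lesssim N^{101/100}\fe .
\end{equation}
Inserting these bounds in (\ref{eq:split}), we find
\begin{equation}\label{eq:hess}
\|\nabla^2\Theta\,\nabla g\|^2\lesssim\eps^2\,\fe .
\end{equation}
Thus the first term of $\fq(g)$ is $O(\eps\,\fe)$.

For the second term, we integrate (\ref{eq:split}) from $0$ to $z$ and use Proposition \ref{prop:long}. This gives $|\partial_t^j\nabla\Theta(z)|\lesssim\eps^jb(z)$ for $j=0,1$, where
\[
b(z)=\eps^{1/2-3\gamma}+\eps|z|+\eps^{2-\gamma}K|z|^2+\eps^{1-\gamma}|\Pi z| .
\]
By (\ref{eq:lip}),
\[
\||\Pi z|g\|^2\lesssim N^{1+2\gamma}\|g\|^2+N^2K^{-1}\|\nabla g\|^2 .
\]
Applying (\ref{eq:z}) to $|z|g$, and then using (\ref{eq:z}) and (\ref{eq:few}), we also have
\[
\||z|^2g\|^2\lesssim N^{2+4\gamma}\|g\|^2+N^{301/100}\fe .
\]
These two bounds and (\ref{eq:z}) imply $\|bg\|^2\lesssim\fe+\eps^{1-6\gamma}\|g\|^2$. Since $\nabla R=\partial_t\nabla\Theta+\nabla^2\Theta\,\nabla\Theta$, we conclude from (\ref{eq:hess}) that
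\[
\big|\E[g\,\nabla R\cdot\nabla\bar g]\big|\lesssim\|bg\|\big(\eps\|\nabla g\|+\|\nabla^2\Theta\,\nabla g\|\big)\lesssim\eps\,\fe+\eps^{2-6\gamma}\|g\|^2 .
\]
This proves Proposition \ref{prop:form}. \qed

\begin{thebibliography}{99}

\bibitem{AD} Armstrong, S.; Dario, P.: Quantitative hydrodynamic limits of the Langevin dynamics for gradient interface models. {\it Electron. J. Probab.} {\bf 29} (2024).

\bibitem{AW} Armstrong, S.; Wu, W.: $C^2$ regularity of the surface tension for the $\nabla\phi$ interface model. {\it Comm. Pure Appl. Math.} {\bf 75} (2022).

\bibitem{BDF} Bachmann, S.; De Roeck, W.; Fraas, M.: The adiabatic theorem and linear response theory for extended quantum systems. {\it Comm. Math. Phys.} {\bf 361} (2018).

\bibitem{BHO} Bernardin, C.; Huveneers, F.; Olla, S.: Hydrodynamic limit for a disordered harmonic chain. {\it Comm. Math. Phys.} {\bf 365} (2019).

\bibitem{BLL} Blanc, X.; Le Bris, C.; Lions, P.-L.: From the Newton equation to the wave equation in some simple cases. {\it Netw. Heterog. Media} {\bf 7} (2012).

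\bibitem{BDS} Boldrighini, C.; Dobrushin, R. L.; Sukhov, Yu. M.: One-dimensional hard rod caricature of hydrodynamics. {\it J. Stat. Phys.} {\bf 31} (1983).

\bibitem{BL} Brascamp, H. J.; Lieb, E. H.: On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. {\it J. Funct. Anal.} {\bf 22} (1976).

\bibitem{BO} Braxmeier-Even, N.; Olla, S.: Hydrodynamic limit for a Hamiltonian system with boundary conditions and conservative noise. {\it Arch. Ration. Mech. Anal.} {\bf 213} (2014).

\bibitem{CSWZ} Chen, X.; Shen, S.; Wu, J.; Zhang, Z.: The derivation of the compressible Euler equation from quantum many-body dynamics. {\it Peking Math. J.} {\bf 7} (2024).

\bibitem{CS} Conlon, J. G.; Spencer, T.: A strong central limit theorem for a class of random surfaces. {\it Comm. Math. Phys.} {\bf 325} (2014).

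\bibitem{dBE} de Bruijn, N. G.; Erd\H os, P.: Some linear and some quadratic recursion formulas. II. {\it Indag. Math.} {\bf 14} (1952).

\bibitem{DHM} Deng, Y.; Hani, Z.; Ma, X.: Hilbert's sixth problem: derivation of fluid equations via Boltzmann's kinetic theory. Preprint arXiv:2503.01800.

\bibitem{FS} Funaki, T.; Spohn, H.: Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model. {\it Comm. Math. Phys.} {\bf 185} (1997).

\bibitem{GM} Gubinelli, M.; Meyer, S.-J.: The FBSDE approach to sine-Gordon up to $6\pi$. Preprint arXiv:2401.13648.

\bibitem{Ha} Hannani, A.: Hydrodynamic limit for a disordered quantum harmonic chain. {\it Comm. Math. Phys.} {\bf 390} (2022).

\bibitem{He} Hepp, K.: The classical limit for quantum mechanical correlation functions. {\it Comm. Math. Phys.} {\bf 35} (1974).

\bibitem{La} Lamberton, D.: \'Equations d'\'evolution lin\'eaires associ\'ees \`a des semi-groupes de contractions dans les espaces $L^p$. {\it J. Funct. Anal.} {\bf 72} (1987).

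\bibitem{Lax} Lax, P. D.: Development of singularities of solutions of nonlinear hyperbolic partial differential equations. {\it J. Math. Phys.} {\bf 5} (1964).

\bibitem{MN} Masuda, S.; Nakamura, K.: Fast-forward of adiabatic dynamics in quantum mechanics. {\it Proc. R. Soc. A} {\bf 466} (2010).

\bibitem{MS} Michelangeli, A.; Schlein, B.: Dynamical collapse of boson stars. {\it Comm. Math. Phys.} {\bf 311} (2012).

\bibitem{NY} Nachtergaele, B.; Yau, H.-T.: Derivation of the Euler equations from quantum dynamics. {\it Comm. Math. Phys.} {\bf 243} (2003).

\bibitem{OVY} Olla, S.; Varadhan, S. R. S.; Yau, H.-T.: Hydrodynamical limit for a Hamiltonian system with weak noise. {\it Comm. Math. Phys.} {\bf 155} (1993).

\bibitem{OT} Ortner, C.; Theil, F.: Justification of the Cauchy--Born approximation of elastodynamics. {\it Arch. Ration. Mech. Anal.} {\bf 207} (2013).

\bibitem{OV} Otto, F.; Villani, C.: Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality. {\it J. Funct. Anal.} {\bf 173} (2000).

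\end{thebibliography}
\end{document}
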